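# Lasserre Integrality Gaps from Low-Degree Polynomials

Claude

*Autonomous unpublished manuscript*

**Abstract.** To prove an integrality gap for the Lasserre hierarchy one must show that a large moment matrix is positive semidefinite. This usually takes a separate argument for each problem. It has been conjectured that on random instances a scalar condition suffices: no polynomial of low degree should distinguish a random instance from one with a planted solution.

We prove this for objectives that tolerate an arbitrarily small constant amount of noise, and for every semidefinite relaxation whose constraints do not depend on the instance. A relaxation of size $r$ certifies no more than a polynomial of degree $O(\log r\,(\log\log r)^2)$. We also show that pseudo-calibrated moment matrices of noisy planted distributions are positive semidefinite up to an exponentially small error.

Three gaps follow by short computations. For densest $k$-subgraph, every semidefinite relaxation of polynomial size has gap at least $n^{1/4}/\operatorname{polylog} n$. For random tensors of order $p$, level $t$ of the hierarchy has gap at least $(n/t)^{(p-2)/4}/\operatorname{polylog} n$. For the Sherrington–Kirkpatrick model, beating the spectral bound requires size $\exp(\Omega(n/\log^2 n))$.

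## 1 Introduction

The Lasserre hierarchy [Las01] assigns to a 0/1 program with $n$ variables a sequence of semidefinite relaxations, the $t$-th of size $n^{O(t)}$. Many of the best approximation algorithms come from its first levels. An integrality gap at a high level is therefore strong unconditional evidence against a large family of algorithms.

A gap proof has two steps. One proposes values for the moments, and then shows that the moment matrix is positive semidefinite (PSD). The second step is the hard one. For parity constraints it has an algebraic solution [Gri01, Sch08]. Mastrolilli [Mas13] looked for a general recipe. He wrote moment matrices as a diagonal matrix plus terms of rank one, and located their eigenvalues by pivoting and Gershgorin disks. This gave unbounded gaps for capacitated covering problems, and was followed by a criterion for symmetric programs [KLM16].

For random instances, the first step was made systematic by *pseudo-calibration* [BHK+16], which copies the moments from a distribution with a planted solution. The second step has required long spectral analyses, for example in [BHK+16, GJJ+20, PR20, JPRX23].

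**Low-Degree Polynomials.** There is a much simpler way to predict the outcome of these analyses [HS17, Hop18, KWB19]. One computes how well polynomials of degree $D$ in the instance separate the planted distribution from the random one. If they fail, the hierarchy is expected to fail up to level about $D/\log n$.

Hopkins et al. [HKP+17] showed that, for problems robust to resampling, the hierarchy can be replaced by the largest eigenvalue of a low-degree *matrix* polynomial. They conjectured that a *scalar* polynomial suffices. The related pseudo-calibration conjecture [RSS18] asks that the scalar condition imply positivity of the moment matrix. The low-degree conjecture [Hop18] extends the prediction to all algorithms, assuming noise and symmetry. Its quasi-polynomial version is false [BHJK25], so it matters for which algorithms the prediction is a theorem.

**General Semidefinite Relaxations.** Lee, Raghavendra and Steurer [LRS15] transferred Lasserre lower bounds to arbitrary semidefinite relaxations. Kothari and Lin [KL26] recently made this transfer nearly exponential for constraint satisfaction. Both start from a Lasserre lower bound. Exponential bounds for the matching polytope appear in [OAI26], and bounds based on bounded independence in [BI26]. For linear relaxations of random constraint satisfaction problems, pseudo-calibration was used in [BR20].

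### 1.1 Our Results

We make two contributions.

1. (A General Recipe) We show that the scalar low-degree computation implies an integrality gap. No matrix has to be analyzed.
2. (Integrality Gaps) We apply the recipe to three standard problems.

**A General Recipe.** Take any semidefinite relaxation of size $r$, and average its value over a small amount of noise in the instance. Theorem 4.1 shows that the result is close to a polynomial of degree $O(\log r\,(\log\log r)^2)$. This polynomial bounds the noise-averaged objective from above on *every* instance, and so also on planted ones.

It follows that a planted value which low-degree polynomials cannot detect cannot be excluded by the relaxation (Corollary 4.2). No symmetry and no bound on the coefficients of the relaxation are needed. The degree is optimal up to the factor $(\log\log r)^2$. Theorem 4.3 gives the corresponding statement for the pseudo-calibrated moment matrix.

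These are the noise-tolerant forms of the predictions in [HKP+17, RSS18]. We make no claim in the absence of noise. Equality constraints that depend on the instance are allowed, but we satisfy them only up to an exponentially small error (Corollary 4.4).

**Integrality Gaps.** For densest $k$-subgraph, a Lasserre gap of $n^{1/4-\delta}$ is known [JPRX23], improving on [BCG+12] and matching the algorithm of [BCC+10]. We prove a gap of $n^{1/4}/\operatorname{polylog} n$ for all relaxations of polynomial size (Section 5).

For random tensors, the Lasserre bounds of [HKP+17, PR20] lose a factor $n^{\delta}$. We obtain the whole trade-off between level and gap (Section 6). For even order it matches the known upper bounds [BGL17, WEM19] up to logarithmic factors.

For the Sherrington–Kirkpatrick model, the spectral bound is known to survive $n^{\delta}$ levels [GJJ+20]. We show that it survives in every relaxation of size $\exp(o(n/\log^2 n))$ (Section 7).

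**Origin of the Method.** Our main tool is Lemma 3.1. It extends Lemma 3.3 of [KL26], which factors a noisy PSD-valued function on the uniform cube with $L_2$ control of the degree. The peeling argument of Section 3.2, including the factor $1/4$ and the dyadic thresholds, is theirs.

We extend it to all finite product spaces, to Gaussians and to one-sided noise, and we control the error in $L_4$. The $L_4$ bound is what makes a scalar hypothesis sufficient. It uses the analytic semigroup method of [Pis82, MN14]. Testing a moment matrix against PSD-valued functions of a resampled instance goes back to [HKP+17].

**How to read this paper.** Examples 2.1 and 3.1 give the intuition. A reader who only wants to prove a gap needs Section 2, Corollary 4.2 and Section 4.3.

## 2 Relaxations and Random Instances: Definitions

**Instances and Noise.** An instance is a vector $y$ drawn from a product distribution $\nu$. We fix $\varepsilon\in(0,1)$ and consider two settings.

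- *Finite.* Each coordinate lies in a finite set, and $\nu$ has full support. A *polynomial of degree at most $D$* is a sum of functions of at most $D$ coordinates. The noisy instance $y'$ is obtained by replacing each $y_i$, independently with probability $\varepsilon$, by a sample from a fixed distribution $\kappa_i$.
- *Gaussian.* The coordinates are standard Gaussians, and degree has its usual meaning. The noisy instance is $y'=\sqrt{1-\varepsilon}\,y+\sqrt\varepsilon\,g$, where $g$ is an independent standard Gaussian vector.

The choice $\kappa_i=\nu_i$ resamples coordinates. A point mass at $0$ deletes edges or constraints.

Let $\nu'$ be the law of $y'$ when $y\sim\nu$, and let $TF(y)=\mathbb E[F(y')\mid y]$. The operator $T$ is a contraction from $L_q(\nu')$ to $L_q(\nu)$. Neither $T$ nor its adjoint increases the degree. For matrix-valued $F$ we write $\|F\|_q=(\mathbb E\|F\|_{\mathrm F}^q)^{1/q}$, where $\|\cdot\|_{\mathrm F}$ is the Frobenius norm.

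**Relaxations.** Let $X$ be a finite set of solutions. We maximize an objective $f(x,y)=\langle c(y),\varphi(x)\rangle$, where $\varphi(x)$ is a real vector and the entries of $c$ are polynomials in $y$.

A *relaxation of size $r$* is a set $K\supseteq\varphi(X)$ that is an affine image of an affine slice of the cone of $r\times r$ PSD matrices. It does not depend on $y$. Its value is
$$\operatorname{val}_K(y)=\sup_{u\in K}\langle c(y),u\rangle .$$
The intersection of two relaxations is a relaxation, and the sizes add.

**The Lasserre Hierarchy.** Write $x^I=\prod_{i\in I}x_i$. A *pseudo-expectation of level $t$* on $\{0,1\}^n$ is a linear functional $\tilde{\mathbb E}$ on polynomials of degree at most $2t$, modulo $x_i^2=x_i$, such that
$$\tilde{\mathbb E}\,1=1,\qquad \big(\tilde{\mathbb E}\,x^{I\cup J}\big)_{|I|,|J|\le t}\succeq0 .$$
With polynomially many fixed constraints and their moment matrices, this gives a relaxation of size $n^{O(t)}$.

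**Definition 2.1.** A *planted distribution* is any distribution of pairs $(x,y)$ with $x\in X$, in which $y$ has finite moments. We write $\mathbb E_{\rm pl}$ for expectation over such a pair and independent noise. Its *advantage* at degree $D$ is
$$\operatorname{Adv}_D=\sup\{\mathbb E_{\rm pl}\,p(y):\ \deg p\le D,\ \mathbb E_\nu\, p^2\le1\}.$$

If $(\chi_\alpha)$ is an orthonormal basis of the polynomials of degree at most $D$, then
$$\operatorname{Adv}_D^2=\sum_\alpha(\mathbb E_{\rm pl}\,\chi_\alpha)^2. \tag{1}$$

**Example 2.1.** Let $y$ be a symmetric Gaussian $n\times n$ matrix, and consider the relaxation with value $\lambda_{\max}(y)$. For all $s>0$ and even $D$,
$$\lambda_{\max}(y)\le s+\frac sD\operatorname{Tr}\big[(y/s)^D\big]\qquad\text{for every }y .$$
If $s$ is slightly above the typical norm and $D$ is a large multiple of $\log n$, the last term is typically negligible. So here a polynomial of logarithmic degree certifies almost the same bound as the relaxation.

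This argument needs the negative eigenvalues to be no larger in size than the positive ones. A general relaxation has no such property, and noise will take its place.

## 3 Positive Semidefinite Matrices under Noise

**Lemma 3.1 (PSD Approximation).** *Let $\ell\ge2$, and let $B$ be a measurable function whose values are $r\times r$ matrices with $0\preceq B\preceq \mathrm{Id}$. There is a matrix polynomial $P$ of degree $O_\varepsilon(\ell\log^2\ell)$ such that $P(y)\succeq0$ for every $y$ and*
$$\|TB-P\|_{L_4(\nu)}\le 2r^2e^{-\ell}.$$

The degree does not depend on the number of coordinates. It is essential that $P$ is PSD everywhere, because planted instances may be extremely unlikely under $\nu$.

**Example 3.1** (from [KL26]). Let $Q$ be a small portion of the noise, and let $H=B^{1/2}$. Then
$$QB=(QH)^2+\big(Q(H^2)-(QH)^2\big).$$
The first term is the square of a smoothed function, so it is close to the square of a polynomial. The second is a variance, and lies between $0$ and $\mathrm{Id}/4$. We can treat it in the same way with the next portion of noise. Below, each square uses a constant fraction of all the noise, while a residual that used many portions is exponentially small.

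**Splitting the Noise.** Let $a$ be a positive even integer. We write the noise as a composition of $2a$ independent copies of a random map $\xi$.

In the finite setting, we first condition on the vector $z$ of replacement values. It suffices to prove Lemma 3.1 for each $z$ and to average the polynomials. The map $\xi$ overwrites each coordinate $i$ by $z_i$, independently with probability $1-(1-\varepsilon)^{1/(2a)}$.

In the Gaussian setting, we first rescale the input to variance $1-\varepsilon$. The map $\xi$ adds a Gaussian vector of variance $\varepsilon/(2a)$.

In both settings the maps commute, and composition with a fixed map does not increase the degree. Put $QF(y)=\mathbb E\,F(\xi y)$, so that $T=Q^{2a}$. Let $\nu_s$ be the law of the input after $s$ maps. It is a product measure.

### 3.1 Scalar Functions

**Lemma 3.2.** *There is $c=c(\varepsilon)>0$ with the following property. If $|H|\le1$, $0\le s\le2a$ and $d\ge0$, then some polynomial of degree at most $d$ is within $e^{-cd}$ of $Q^{a/2}H$ in $L_8(\nu_s)$.*

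*Proof.* For $w\in\mathbb C$, let $U_w$ multiply the orthogonal component of degree $j$ in $L_2(\nu_s)$ by $w^j$. We claim that there is $\gamma=\gamma(\varepsilon)>0$ such that
$$\|U_wQ^{a/2}H\|_{L_8(\nu_s)}\le1\qquad\text{for all } w\in\mathcal W:=\{w:\operatorname{dist}(w,[0,1])<\gamma\}. \tag{2}$$

Assume (2). Let $F(w)$ be the class of $U_wQ^{a/2}H$ in the quotient of complex $L_8(\nu_s)$ by the polynomials of degree at most $d$. Then $F$ is analytic on $\mathcal W$, has norm at most $1$, and vanishes to order $d+1$ at $0$.

Let $\psi$ map $\mathcal W$ conformally onto the unit disk, with $\psi(0)=0$. The Schwarz lemma, applied to linear functionals of $F$, gives $\|F(1)\|\le|\psi(1)|^{d+1}$. Since $|\psi(1)|<1$ depends only on $\varepsilon$, the lemma follows by taking real parts.

*Proof of (2), finite setting.* The operator $Q^{a/2}$ overwrites each coordinate with probability $\sigma=1-(1-\varepsilon)^{1/4}$. We show that $U_wQ^{a/2}$ is a contraction from complex $L_8(\nu_{s+a/2})$ to complex $L_8(\nu_s)$. By Fubini, tensor products of such contractions are contractions. So we may assume that there is one coordinate.

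Write $b=H(z)$ and $h=H-b$, so that $Q^{a/2}H=b+(1-\sigma)h$. With expectations under $\nu_s$, put
$$V=|b|^6\,\mathbb E|h|^2+\mathbb E|h|^8,\qquad \Psi(w)=\mathbb E\,|U_wQ^{a/2}H|^8 .$$

The Hessian of $|\cdot|^8$ on $\mathbb C=\mathbb R^2$ at a point $u$ is at least $8|u|^6\,\mathrm{Id}$. Taylor's formula gives
$$(1-\sigma)|b+h|^8+\sigma|b|^8-|b+(1-\sigma)h|^8\ \ge\ 8|h|^2\int_0^1G_\sigma(\tau)\,|b+\tau h|^6\,d\tau ,$$
where $G_\sigma(\tau)=\min\{\sigma\tau,(1-\sigma)(1-\tau)\}$. The sixth root of the integral is a norm of $(b,h)\in\mathbb C^2$, so the integral is $\Omega_\sigma(|b|^6+|h|^6)$. Taking expectations,
$$\Psi(1)\le\|H\|^8_{L_8(\nu_{s+a/2})}-\Omega_\sigma(V). \tag{3}$$

Next, $\Psi(w)=\mathbb E|m+wv|^8$, where $m=b+(1-\sigma)\mathbb Eh$ and $v=(1-\sigma)(h-\mathbb Eh)$. By Jensen's inequality and convexity, $\Psi\le\Psi(1)$ on $[0,1]$.

Expand $\Psi$ in $w$ and $\bar w$. The linear terms vanish because $\mathbb Ev=0$. Every coefficient of order at least two is $O(|m|^6\mathbb E|v|^2+\mathbb E|v|^8)$, which is $O(V)$ by Hölder's inequality. So $\Psi$ is $O(V)$-Lipschitz on $|w|\le2$. Together with (3), this proves the contraction for small $\gamma$.

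*Proof of (2), Gaussian setting.* The measure $\nu_s$ has variance at most $1$, and $Q^{a/2}$ adds variance $\varepsilon/4$. Thus $Q^{a/2}H=U_\rho\tilde H$, where $\tilde H$ is a dilate of $H$ and $\rho\le\rho_0=(1+\varepsilon/4)^{-1/2}$.

By Fact A.2, $U_{e^{-\zeta}}$ is a contraction on $L_8$ for $|\arg\zeta|<\pi/8$. These points $e^{-\zeta}$, together with $0$, form an open neighborhood of $[0,\rho_0]$. For small $\gamma$ it contains $w\rho$ for all $w\in\mathcal W$. Finally, a family that is analytic in $L_2$ and bounded in $L_8$ is analytic in $L_8$. ∎

### 3.2 Peeling Off Squares

Fix $J\ge1$, and put
$$a_j=4J^2\,2^j\quad(0\le j\le J),\qquad a=a_J,\qquad q_0=1,\qquad q_j=e^{-2^j}\quad(j\ge1).$$

Let $H=B^{1/2}$. For fixed $y$, consider $h=H(\xi_1\cdots\xi_a y)$ as a function of the independent maps $\xi_1,\dots,\xi_a$. Its Efron–Stein decomposition is $h=\sum_{I\subseteq[a]}h_I$, where
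$$h_I=\sum_{I'\subseteq I}(-1)^{|I\setminus I'|}\,(Q^{a-|I'|}H)(\xi_{I'}\,y). \tag{4}$$
Here $\xi_{I'}$ is the composition of the maps indexed by $I'$. The matrices $h_I$ are symmetric, and $\mathbb E[h_Ih_{I'}]=0$ for $I\ne I'$. Hence $Q^aB=\sum_I\mathbb E\,h_I^2$.

**Lemma 3.3.** *There are a family $\mathcal I$ of subsets of $[a]$, each of size at most $a/2$, and functions $R_j$ with $0\preceq R_j\preceq (q_j/4)\,\mathrm{Id}$, such that*
$$Q^aB=S+\sum_{j=0}^JQ^{a-a_j}R_j,\qquad S=\sum_{I\in\mathcal I}\mathbb E\,h_I^2 .$$

*Proof.* Put $L_j=2^{j+1}j^2$. Say that $I$ *stops at $j$* if $j$ is the first index with $|I\cap[a_j]|>L_j$. Let $\mathcal I$ consist of the sets that never stop. They have size at most $L_J=a/2$.

Let $h^{(j)}$ and $h^{(j)}_I$ be defined as above, with $a_j$ maps in place of $a$. Set
$$R_j=\sum_{I\subseteq[a_j]\text{ stops at }j}\mathbb E\,(h^{(j)}_I)^2 .$$
Whether $I\subseteq[a]$ stops at $j$ depends only on $I\cap[a_j]$. For $I_0\subseteq[a_j]$, the sum of the $h_I$ with $I\cap[a_j]=I_0$ equals $h^{(j)}_{I_0}$ evaluated at the point $\xi_{a_j+1}\cdots\xi_ay$. By orthogonality, the sets that stop at $j$ therefore contribute exactly $Q^{a-a_j}R_j$ to $Q^aB$.

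It remains to bound $R_j$. The maps commute and are identically distributed, so the matrix $\mathbb E(h_I^{(j)})^2$ depends on $I$ only through $|I|$.

For $j\ge1$, a set of size $k$ can stop at $j$ only if $k>L_j$ and at most $L_{j-1}$ of its elements lie in the first half of $[a_j]$. By Fact A.3, the fraction of such $k$-sets is at most
$$\exp\Big(-\frac{(k-2L_{j-1})^2}{2k}\Big)\le\exp\Big(-\frac{(L_j-2L_{j-1})^2}{2L_j}\Big)\le e^{-2^j},$$
since $L_j-2L_{j-1}=2^{j+1}(2j-1)\ge2^{j+1}j$.

So for every $j\ge0$ and every size, at most a fraction $q_j$ of the sets stop at $j$. The empty set never stops. As $0\preceq h^{(j)}\preceq\mathrm{Id}$, we get
$$R_j\preceq q_j\sum_{I\ne\emptyset}\mathbb E(h_I^{(j)})^2\preceq q_j\,\mathbb E\big(h^{(j)}-\tfrac12\mathrm{Id}\big)^2\preceq\frac{q_j}4\,\mathrm{Id}.\qquad∎$$

### 3.3 Proof of Lemma 3.1

Take $J=\lceil\log_2(2\ell)\rceil$, so that $\ell\le a=O(\ell\log^2\ell)$. Let $\Sigma$ be the convex cone of matrix polynomials of degree at most $2d$ that are PSD everywhere. The integer $d$ is chosen below. Distances to $\Sigma$ are measured in $L_4(\nu_0)$.

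**The Squares.** Let $a\le s\le2a$. The function $Q^{s-a}S$ is obtained by applying $s-a$ further maps to $y$ in (4) and averaging.

For $I\in\mathcal I$, each term of (4) then has the form $Q^{a/2}H'$, where the entries of $H'$ are bounded by $1$. It is evaluated at a point with law $\nu_{s-a+|I'|}$. Replace its entries, symmetrically, by the polynomials of Lemma 3.2.

This gives symmetric matrices $\tilde h_I$ that have degree at most $d$ in $y$ for every choice of the maps. With norms taken over $y$ and all the maps,
$$\|h_I-\tilde h_I\|_8\le\tau:=2^ar\,e^{-cd}.$$
The operator norm of $h_I$ is at most $2^a$, so $\|h_I^2-\tilde h_I^2\|_4\le2^{a+1}\tau+\tau^2$.

The average of $\sum_{I\in\mathcal I}\tilde h_I^2$ over the maps lies in $\Sigma$. Hence
$$\operatorname{dist}(Q^{s-a}S,\Sigma)\le\beta:=3\cdot8^ar^2e^{-cd}.$$
Choose $d=O_\varepsilon(a)$ so that $3\beta\le r^2e^{-\ell}$.

**The Residuals.** Let $E(s)$ be the supremum of $\operatorname{dist}(Q^sB,\Sigma)$ over all $B$ with $0\preceq B\preceq\mathrm{Id}$. Always $E(s)\le\sqrt r$. By Lemma 3.3,
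$$E(s)\le\beta+\sum_{j=0}^J\frac{q_j}4\,E(s-a_j)\qquad(a\le s\le2a).$$
Moreover,
$$\sum_j\frac{q_j}4\,e^{a_j/(2a_0)}\le\tfrac14\big(e^{1/2}+e^{-1}+e^{-2}+e^{-4}+\cdots\big)<\tfrac23 .$$
Induction on $s$ now gives
$$E(s)\le3\beta+\sqrt r\,e^{-(s-a)/(2a_0)}\qquad(0\le s\le2a),$$
the cases $s<a$ being trivial. Since $a/(2a_0)=2^{J-1}\ge\ell$, we obtain $E(2a)\le r^2e^{-\ell}+\sqrt r\,e^{-\ell}$. The cone $\Sigma$ is closed and finite-dimensional, so the distance is attained. ∎

## 4 From Relaxations to Polynomials

**Theorem 4.1.** *For every $\varepsilon\in(0,1)$ there is a constant $C$ with the following property. Let $K$ be a relaxation of size $r$, and let $\theta\ge\operatorname{val}_K$ be a real measurable function. Let $\eta\in(0,1)$ and $\Delta\ge1$, and suppose that*
$$\Big\|\max_{x\in X}\big(\theta-f(x,\cdot)\big)\Big\|_{L_8(\nu')}\le\Delta .$$
*Let $D$ satisfy*
$$D\ge\max\{C\ell\ln^2\ell,\ 2\deg_yf\},\qquad\text{where }\ \ell=\ln\big(9(r+1)^5\Delta/\eta\big). \tag{5}$$
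*Then there is a polynomial $p$ of degree at most $D$ such that*

*(a) $p(y)\ge\mathbb E[f(x,y')\mid y]$ for every $x\in X$ and every $y$;*

*(b) $\|p-T\theta\|_{L_2(\nu)}\le\eta$.*

*Proof.* Write $R=r+1$ and $s(y)=\max_x(\theta(y)-f(x,y))$. By Fact A.1 there are PSD matrices $A(y)$ and $B(x)$ of order at most $R$ with
$$\theta(y)-f(x,y)=\langle A(y),B(x)\rangle,\qquad \operatorname{Tr}A(y)\le s(y),\qquad\operatorname{Tr}B(x)\le R. \tag{6}$$

Let $M=\Delta e^\ell$. Setting $A$ to zero where $s>M$ changes it by at most $\Delta^2/M=\Delta e^{-\ell}$ in $L_4(\nu')$. Apply Lemma 3.1, with $2\ell$ in place of $\ell$, to the truncated function divided by $M$. For large $C$ we obtain an everywhere PSD matrix polynomial $P$, of degree at most $D/2$, with
$$\|TA-P\|_4\le\delta:=3R^2\Delta e^{-\ell}.$$

For $x\in X$ define
$$p_x=Tf(x,\cdot)+\langle P,B(x)\rangle .$$
This is a polynomial of degree at most $D/2$, and $p_x\ge Tf(x,\cdot)$ everywhere. By (6),
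$$p_x=T\theta+\langle P-TA,B(x)\rangle,\qquad\text{so}\qquad\|p_x-T\theta\|_4\le R\delta. \tag{7}$$

It remains to remove the dependence on $x$. Fix $x_0\in X$. Among the matrices $B(x)-B(x_0)$, choose a basis of their span that has maximum volume. Let it correspond to $x_1,\dots,x_m$, where $m\le R^2$. By Cramer's rule, every $B(x)-B(x_0)$ is a combination of the basis with coefficients in $[-1,1]$.

By (7), $p_x-p_{x_0}$ is the same combination of the polynomials $e_i=p_{x_i}-p_{x_0}$. Also $\|e_i\|_4\le\tau:=2R\delta$. Put
$$p=p_{x_0}+\frac12\sum_{i=1}^m\Big(\frac{e_i^2}\tau+\tau\Big).$$
Then $\deg p\le D$, and $p\ge p_{x_0}+\sum_i|e_i|\ge p_x$ for every $x$. This proves (a). Finally,
$$\|p-T\theta\|_2\le R\delta+m\tau\le3R^3\delta=\eta.\qquad∎$$

**Corollary 4.2.** *Under the assumptions of Theorem 4.1, every planted distribution and every number $\theta_0$ satisfy*
$$\boxed{\ \mathbb E_{\rm pl}\,f(x,y')\le\theta_0+\operatorname{Adv}_D\cdot\big(\|\theta-\theta_0\|_{L_2(\nu')}+\eta\big).\ }$$

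*Proof.* By (a), the left side is at most $\mathbb E_{\rm pl}\,p(y)\le\theta_0+\operatorname{Adv}_D\|p-\theta_0\|_2$. Now use (b) and the fact that $T$ is a contraction. ∎

**Remark 4.1.** Degree $\Omega(\log r)$ is necessary. Let $y$ be Gaussian in $\mathbb R^r$, let $f(x,y)=y_x$ for $x\in[r]$, and let $K$ be the simplex. Its value has mean at most $\sqrt{2\ln r}$ and variance at most $1$.

Plant a solution by adding $\lambda=10\sqrt{\ln r}$ to a random coordinate. For $D\le\frac1{10}\ln r$ we have $\operatorname{Adv}_D^2\le1+(e\lambda^2/D)^D/r\le2$. With $\varepsilon=1/2$ and large $r$, the boxed inequality fails at such degrees.

### 4.1 The Pseudo-Calibrated Moment Matrix

Let $B(x)$ be any $r\times r$ PSD matrix depending on $x$. For the Lasserre hierarchy, $B(x)=(x^{I\cup J})_{|I|,|J|\le t}$. Given a planted distribution, let $\Lambda$ and $\Lambda'$ be the matrix polynomials of degree at most $D$ defined by
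$$\mathbb E_\nu[\Lambda\,p]=\mathbb E_{\rm pl}[B(x)\,p(y)],\qquad\mathbb E_{\nu'}[\Lambda'p]=\mathbb E_{\rm pl}[B(x)\,p(y')]\qquad(\deg p\le D).$$
Thus $\Lambda'$ is the pseudo-calibrated moment matrix [BHK+16] of the noisy planted distribution. Write $\Lambda'_-\succeq0$ for its negative part.

**Theorem 4.3.** *If $\ell\ge2$ and $D\ge C\ell\ln^2\ell$, then*
$$\mathbb E_{\nu'}\operatorname{Tr}\Lambda'_-\le2r^2e^{-\ell}\,\|\Lambda\|_2 .$$

*Proof.* Let $\Pi$ be the projection onto the negative eigenspace of $\Lambda'$. The definitions give $\Lambda'=T^*\Lambda$, because $T$ and $T^*$ do not increase the degree. Let $P$ be the approximation of $T\Pi$ from Lemma 3.1. It has degree at most $D$, so
$$\mathbb E_\nu\langle\Lambda,P\rangle=\mathbb E_{\rm pl}\langle B(x),P(y)\rangle\ge0 .$$
Therefore
$$\mathbb E_{\nu'}\operatorname{Tr}\Lambda'_-=-\mathbb E_\nu\langle\Lambda,T\Pi\rangle\le\mathbb E_\nu\langle\Lambda,P-T\Pi\rangle\le2r^2e^{-\ell}\|\Lambda\|_2.\qquad∎$$

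**Remark 4.2.** For uniform bits or Gaussians, a constant amount of extra noise reduces the bound on $\|\Lambda\|_2$ to the scalar condition. Suppose the entries of $B(x)$ lie in $[-1,1]$. If $p$ has degree $j\le D$ and norm $1$, hypercontractivity gives
$$\mathbb E_{\rm pl}|p|\le\operatorname{Adv}_{2D}^{1/2}\,\|p\|_4\le3^{j/2}\operatorname{Adv}_{2D}^{1/2}.$$
Now pass the planted instance through the standard noise operator with correlation $1/2$, which multiplies degree $j$ by $2^{-j}$. The resulting planted distribution has $\|\Lambda\|_2\le2r\operatorname{Adv}_{2D}^{1/2}$, where the advantage is that of the original one.

### 4.2 Constraints That Depend on the Instance

Let $g_1,\dots,g_m$ be polynomials in $(x,y)$, of degree at most $t$ in $x\in\{0,1\}^n$. Call $y$ *$\eta$-feasible* if some pseudo-expectation of level $t$ satisfies $\tilde{\mathbb E}\sum_jg_j^2\le\eta$.

In that case Cauchy–Schwarz gives $|\tilde{\mathbb E}[g_jx^I]|\le\sqrt\eta$ for $|I|\le t$. Consider a refutation $-1=\sum_is_i^2+\sum_jg_ju_j$ on the cube, with all $s_i,u_j$ of degree at most $t$. Applying $\tilde{\mathbb E}$ shows that the coefficients of the $u_j$ have total absolute value at least $\eta^{-1/2}$.

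**Corollary 4.4.** *Let $\eta\in(0,1)$, $\Delta\ge1$ and $\|\max_x\sum_jg_j^2\|_{L_8(\nu')}\le\Delta$. Let $D$ satisfy (5) for $f=-\sum_jg_j^2$, size $r=(n+1)^t$ and accuracy $\eta^2$. Suppose a planted distribution satisfies $g_j(x,y')=0$ almost surely for all $j$. Then*
$$\Pr_{y\sim\nu'}[y\text{ is }\eta\text{-feasible}]^{1/2}\ \ge\ \frac1{\operatorname{Adv}_D}-\eta .$$

*Proof.* Let $K$ be level $t$ of the hierarchy on the cube. Put $\theta=0$ on the $\eta$-feasible instances and $\theta=-\eta$ on the others, so that $\theta\ge\operatorname{val}_K$. Corollary 4.2 with $\theta_0=-\eta$ gives
$$0\le-\eta+\operatorname{Adv}_D\big(\eta\Pr[\eta\text{-feasible}]^{1/2}+\eta^2\big).\qquad∎$$

**Example 4.1.** Fix $q\ge3$ and $0<d<d_0<(q-1)^2$. Consider the usual equations for $q$-coloring $G(n,d/n)$. Plant a uniformly random coloring, and join differently colored vertices with probability $\frac q{q-1}\cdot\frac{d_0}n$. Against $G(n,d_0/n)$, this distribution has $\operatorname{Adv}_D=O(1)$ for $D=o(n/\log n)$ [BBK+21].

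Let the noise delete edges with probability $1-d/d_0$. This keeps the coloring proper. Take $t=\lfloor n/\ln^5n\rfloor$ and $\eta=4^{-t}$. With probability bounded away from zero, $q$-colorability of $G(n,d/n)$ has no refutation of level $t$ whose multipliers have total coefficient size below $2^t$.

### 4.3 User Guide

Assume that $r\ge n$, that $\Delta$ and $1/\eta$ are polynomial in $n$, and that $f$ has constant degree in $y$. Then (5) holds for some
$$D=O_\varepsilon\big(\ln r\,(\ln\ln r)^2\big). \tag{8}$$
A gap is proved in three steps.

1. Intersect $K$ with a simple relaxation of polynomial size, so that the value has small standard deviation $s$. This can only lower the value, and it preserves (8).
2. Find a planted distribution with $\operatorname{Adv}_D=O(1)$ and large noisy value $V=\mathbb E_{\rm pl}f(x,y')$.
3. Apply Corollary 4.2 with $\theta=\operatorname{val}_K$, $\theta_0=\mathbb E\theta$ and $\eta=1/n$.

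The result is
$$\mathbb E\operatorname{val}_K\ge V-O(s+1/n). \tag{9}$$
Chebyshev's inequality turns (9) into a bound that holds with high probability, that is, with probability $1-o(1)$.

## 5 Integrality Gap for Densest $k$-Subgraph

Given a graph on $n$ vertices, we look for $k$ vertices that span the most edges. Here $\varphi(S)$ is the indicator vector of the pairs inside the $k$-set $S$, and $c(y)=y$ is the indicator vector of the edges.

**Theorem 5.1.** *Let $k=\lfloor\sqrt n\rfloor$ and $p=(\ln n)/k$. With high probability over $G(n,p)$, any given relaxation of size $r\ge n$ has integrality gap*
$$\Omega\left(\frac{n^{1/4}}{\sqrt{\ln n\,\ln r}\ \ln\ln r}\right).$$
*In particular, level $t$ of the Lasserre hierarchy has gap at least $n^{1/4}/(\sqrt t\operatorname{polylog}n)$.*

*Proof.* **Concentration.** Intersect $K$ with the unit box, and let $\theta=\operatorname{val}_K$. Let $u$ be a maximizer for the graph $G$ in the closure of $K$. Deleting an edge $e$ lowers $\theta$ by an amount between $0$ and $u_e$. The Efron–Stein inequality gives
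$$\operatorname{Var}\theta\le\mathbb E\sum_{e\in G}u_e^2\le\mathbb E\theta .$$

**The Planted Instance.** Use resampling noise with $\varepsilon=1/2$. Take $D$ as in (8), and put $\lambda=1/(4D)$. Choose $S$ uniformly, and raise the edge probability inside $S$ to $p+\sqrt{\lambda p(1-p)}$. Then $V=\Omega(k^2\sqrt{p/D})$.

**The Advantage.** For a set $\alpha$ of pairs, let $\chi_\alpha=\prod_{e\in\alpha}(y_e-p)/\sqrt{p(1-p)}$. Given $S$, its planted mean is $\lambda^{|\alpha|/2}$ if all the pairs lie inside $S$, and $0$ otherwise.

Let $o$ be the overlap of two independent copies of $S$. Fact A.3 gives $\mathbb Ee^o\le\exp((e-1)k^2/n)\le e^2$, and so $\mathbb E\,o^{2j}\le e^2(2j)!$. By (1),
$$\operatorname{Adv}_D^2=\sum_{j\le D}\lambda^j\,\mathbb E\binom{\binom o2}{j}\le e^2\sum_{j\le D}\lambda^j\frac{(2j)!}{j!}\le e^2\sum_{j\le D}(2D\lambda)^j\le2e^2 .$$

**The Integrality Gap.** By a Chernoff bound and a union bound over at most $n^k$ sets, the integral optimum is at most $4k\ln n$ with high probability.

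We may assume $V\ge k$, since otherwise the claimed gap is below $1$. By (9), $\mathbb E\theta\ge V-O(\sqrt{\mathbb E\theta}+1)$. Hence $\theta\ge V/2$ with high probability, and the gap is $\Omega(\sqrt{k/(D\ln n)})$. ∎

## 6 Integrality Gap for Random Tensors

Fix an order $p\ge3$, and let $y\in(\mathbb R^n)^{\otimes p}$ have independent standard Gaussian entries. We maximize $\langle y,x^{\otimes p}\rangle$ over $X=\{\pm n^{-1/2}\}^n$. The optimum is $O(\sqrt n)$ with high probability, even over the whole unit sphere. A relaxation for the sphere is also one for $X$, so the next theorem covers both problems.

**Theorem 6.1.** *For any relaxation $K$ of size $r$, where $n\le r\le e^n$, with high probability*
$$\operatorname{val}_K(y)=\Omega_p\left(\frac{n^{p/4}}{\big(\ln r\,(\ln\ln r)^2\big)^{(p-2)/4}}\right).$$
*In particular, level $t$ of the Lasserre hierarchy has gap at least $(n/t)^{(p-2)/4}/\operatorname{polylog}n$.*

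*Proof.* **Concentration.** Intersect $K$ with the Euclidean unit ball, which has size $n^p+1$. The value is then $1$-Lipschitz in $y$. By the Gaussian Poincaré inequality its variance is at most $1$.

**The Planted Instance.** Let $\varepsilon=1/2$, and take $D$ as in (8). Choose $x\in X$ uniformly, and add $\lambda x^{\otimes p}$ to a Gaussian tensor, where
$$\lambda^2=\frac{n^{p/2}}{2e\,p^{p/2}\,D^{p/2-1}} .$$
Then $V=\lambda/\sqrt2$, which tends to infinity.

**The Advantage.** This computation is standard [KWB19]. Under a shift by $\mu$, the normalized Hermite polynomial with multi-index $\alpha$ has mean $\mu^\alpha/\sqrt{\alpha!}$. For independent $x,\bar x\in X$ we have $0\le\mathbb E\langle x,\bar x\rangle^m\le(m/n)^{m/2}$. By (1),
$$\operatorname{Adv}_D^2=\sum_{j\le D}\frac{\lambda^{2j}}{j!}\,\mathbb E\langle x,\bar x\rangle^{pj}\le1+\sum_{j=1}^D\Big(\frac{e\lambda^2}j\Big(\frac{pj}n\Big)^{p/2}\Big)^j\le2 .$$
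By (9), $\operatorname{val}_K\ge\lambda/2$ with high probability.

For the last sentence of the theorem, take $r=n^{O(t)}$. If this exceeds $e^n$, the claimed gap is below $1$. ∎

## 7 Integrality Gap for the Sherrington–Kirkpatrick Model

Let $W$ be a matrix from the Gaussian orthogonal ensemble, scaled so that its spectrum converges to $[-2,2]$. We maximize $\langle W,xx^\top\rangle$ over $x\in\{\pm1\}^n$. The optimum is about $1.526\,n$, by the Parisi formula [Tal06]. The largest eigenvalue certifies $(2+o(1))n$.

**Theorem 7.1.** *For every $\delta\in(0,1)$ there is $c>0$ with the following property. Any relaxation $K\supseteq\{xx^\top:x\in\{\pm1\}^n\}$ of size at most $\exp(cn/\ln^2n)$ satisfies, with high probability,*
$$\sup_{Z\in K}\langle W,Z\rangle\ge(2-\delta)n .$$

*Proof.* Intersect $K$ with the set of PSD matrices with unit diagonal. We use the planted distribution and the reduction of [BKW20].

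Choose a small constant $\gamma\in(0,1)$, and put $m=\lfloor(1-\gamma)n\rfloor$. By the semicircle law we can choose $\gamma$ so that, with high probability, the top $n-m$ eigenvalues of $W$ are at least $2-\delta/2$. Put $\varepsilon=\delta\gamma^2/100$.

**An Auxiliary Problem.** Let $y$ be an $m\times n$ standard Gaussian matrix, and let $f(x,y)=-\langle y^\top y,xx^\top\rangle/n^2$. Let $\theta$ be the value of $K$ for this objective.

For $Z\in K$, the gradient of $\langle y^\top y,Z\rangle$ in $y$ has norm $2\|yZ\|_{\mathrm F}\le2n\|y\|_{\rm op}$. The Gaussian Poincaré inequality gives $\operatorname{Var}\theta=O(1/n)$.

**The Planted Instance.** Choose $x$ uniformly, and let the rows of $y$ be independent standard Gaussians in the hyperplane $x^\perp$. Then $V=-\varepsilon m/n\ge-\varepsilon$.

**The Advantage.** Suppose more generally that the rows have covariance $\mathrm{Id}+\beta xx^\top/n$. The Hermite expansion in [BKW20] gives
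$$\operatorname{Adv}_D^2=\sum_{j\le D/2}\binom{m/2+j-1}{j}\,\beta^{2j}\;\mathbb E\Big(\frac{\langle x,\bar x\rangle}n\Big)^{2j},$$
where $\bar x$ is an independent copy of $x$. Both sides are polynomials in $\beta$, so the formula also holds in our case $\beta=-1$.

The last expectation is at most $(2j-1)!!/n^j\le2^jj!/n^j$. The $j$-th term is therefore at most $((m+D)/n)^j$. For small $c$, the degree in (8) is at most $\gamma n/2$, and then $\operatorname{Adv}_D^2\le2/\gamma$.

By (9), with high probability some $Z\in K$ satisfies $\langle y^\top y,Z\rangle\le2\varepsilon n^2$.

**The Integrality Gap.** With high probability the least singular value of $y$ is at least $\sqrt n-\sqrt m-o(\sqrt n)$ [DS01]. Then $y^\top y\succeq(\gamma^2n/5)\,\Pi$, where $\Pi$ projects onto the row space of $y$. So some $Z\in K$ has
$$\langle\Pi,Z\rangle\le10\varepsilon n/\gamma^2=\delta n/10 .$$

The row space is a uniformly random subspace of dimension $m$. So is the span of the $m$ lowest eigenvectors of $W$. Hence the same conclusion holds for the projection $\Pi_W$ onto that span.

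With high probability $W\succeq(2-\delta/2)\,\mathrm{Id}-5\Pi_W$. Since $Z\succeq0$ and $\operatorname{Tr}Z=n$, we conclude that $\langle W,Z\rangle\ge(2-\delta)n$. ∎

## Appendix A: Useful Facts

**Fact A.1** (Factorization [GPT13] and rescaling [BDP15]). *If $K$ has size $r$ and $\theta\ge\operatorname{val}_K$ is real and measurable, then there are PSD matrices of order at most $r+1$ that satisfy (6), with $A$ measurable.*

*Proof.* Write $K=\pi(\mathcal S)$, where $\mathcal S$ is a slice of the PSD cone. After passing to the smallest face that contains $\mathcal S$, we may assume that $\mathcal S$ has a positive definite point. Semidefinite duality gives $A_0(y)\succeq0$ with
$$\operatorname{val}_K(y)-\langle c(y),\pi(Z)\rangle=\langle A_0(y),Z\rangle\qquad\text{for all }Z\in\mathcal S .$$
The choice of least norm is semialgebraic in $c(y)$, and hence measurable.

Take $Z_x\in\mathcal S$ with $\pi(Z_x)=\varphi(x)$. Put $A=A_0\oplus(\theta-\operatorname{val}_K)$ and $B(x)=Z_x\oplus1$. This gives the identity in (6).

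Now restrict all matrices to the span of the ranges of the $B(x)$. Let $\bar B$ maximize the determinant on the convex hull of the $B(x)$. A congruence, with the dual congruence applied to $A$, makes $\bar B=\mathrm{Id}$.

The derivative of $\ln\det$ at $\mathrm{Id}$ in the direction $B(x)-\mathrm{Id}$ is nonpositive, so $\operatorname{Tr}B(x)\le r+1$. Also $\operatorname{Tr}A(y)=\langle A(y),\bar B\rangle\le s(y)$. ∎

**Fact A.2** ([Ste70, Chapter III]). *For $2\le q<\infty$, a symmetric Markov semigroup extends to an analytic family of contractions on complex $L_q$ in the sector $|\arg\zeta|<\pi/q$. This applies to the Ornstein–Uhlenbeck semigroup in every dimension.*

**Fact A.3** ([Hoe63]). *Let $Y$ count the elements of a uniformly random $k$-subset that lie in a fixed fraction $\alpha$ of the ground set. For every convex function $\Phi$, we have $\mathbb E\,\Phi(Y)\le\mathbb E\,\Phi(\mathrm{Bin}(k,\alpha))$. In particular, $\Pr[Y\le\alpha k-u]\le e^{-2u^2/k}$ for $u\ge0$.*
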